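\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage[colorlinks, citecolor=red]{hyperref}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}

\newcommand{\sddbar}{{\sqrt{-1}\partial\bar{\partial}}}
\newcommand{\reg}{{\rm reg}}
\newcommand{\sing}{{\rm sing}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Smoothness of weak K\"{a}hler-Einstein metrics\\ along singular strata}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Weak K\"{a}hler-Einstein metrics on varieties with klt singularities arise as solutions of degenerate Monge-Amp\`{e}re equations \cite{EGZ,BBEGZ} and as Gromov-Hausdorff limits of smooth K\"{a}hler-Einstein manifolds \cite{DS1}. Such a metric $\omega$ on $X$ is smooth on $X^{\reg}$, and the basic problem is to understand it on $X^{\sing}$. Li and Tian \cite{LT} proved that $\omega$ is a smooth orbifold metric near every quotient singularity. By \cite{GKKP} this describes $\omega$ outside a subset of complex codimension 3. They proposed to study the singularities of higher codimension, and they asked for a proof of their theorem that avoids orbifold resolutions.

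The theorem of Li and Tian has been extended to K\"{a}hler spaces (see \cite{GP,KO}), and Hallgren-Zhang \cite{HZ} gave a local proof of its analogue for singular shrinkers. At other singularities, the known results concern the leading order of the metric. The metric completion is an RCD space homeomorphic to $X$ \cite{Sz,GSS}. The tangent cones are algebraic \cite{DS2,LWX}. Under a stability assumption, $\omega$ converges to its tangent cone at a polynomial rate \cite{HS,CS,Zhang}. Regularity of all orders along the singular set is known for cone angles along a smooth divisor \cite{JMR}. To our knowledge, it has not been available for klt singularities that are neither isolated nor quotient singularities. Near such points the curvature is in general unbounded, and there is usually no model metric to work with.

In this paper we prove regularity of all orders, in every codimension and with no assumption on the transverse singularity. We show that the potential of $\omega$ can be differentiated indefinitely in every direction in which $X$, or a local cover of $X$, admits a holomorphic vector field. Below, $\rho$ is the norm of a set of generators of the ideal of $X^{\sing}$. It lies between two powers of the distance to $X^{\sing}$ in a projective embedding. Weak K\"{a}hler-Einstein metrics are recalled in Definition \ref{wkKE}.

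\begin{thm}\label{main}
Let $\omega$ be a weak K\"{a}hler-Einstein metric on a projective klt variety $X$, and let $\phi$ be a bounded potential of $\omega$ on an open set $U$. Let $\pi:Y\to U$ be a finite cover by a normal space that is \'{e}tale over $U^{\reg}$. Let $V_1,\dots,V_k$ be vector fields on $Y^{\reg}$, each of them holomorphic or antiholomorphic. Then
\[
u=V_1V_2\cdots V_k(\pi^*\phi)
\]
extends continuously to $Y$. Over each compact subset of $U$, and for every $\epsilon>0$,
\[
|\nabla u|_{\omega}\le C,\qquad |\sddbar u|_{\omega}\le C_\epsilon\,\rho^{-\epsilon}.
\]
\end{thm}

Let $D^k$ be the polydisc. We call a submanifold $Z\subset X$ a {\it product stratum} if the pair $(X,Z)$ is locally isomorphic to $(D^k\times X',D^k\times\{x'\})$ for some germ $(X',x')$. By \cite{Rossi}, this holds whenever the tangent spaces of $Z$ are spanned by local holomorphic vector fields of $X$. Thus toric and toroidal varieties, spherical varieties, Schubert varieties, generic determinantal varieties and symplectic varieties \cite{Kaledin} are finite unions of product strata. So is any variety locally isomorphic to one of these.

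\begin{cor}\label{strata}
A weak K\"{a}hler-Einstein metric restricts to a smooth K\"{a}hler metric on every product stratum. More generally, suppose that $Y=D^k\times Y'$ in Theorem \ref{main}. Then $y'\mapsto\pi^*\phi(\cdot,y')$ is a continuous map from $Y'$ to $C^\infty(D^k)$, and its values are strictly plurisubharmonic.
\end{cor}

The case $k=n$, in which $Y$ is an orbifold chart, is the theorem of Li and Tian. Our proof of it uses no orbifold resolution. Theorem \ref{main} also bounds the curvature in the directions of vector fields, although the full curvature tensor grows like the inverse square of the distance at the vertex of any non-flat cone.

\begin{cor}\label{curv}
Let $V,W$ be holomorphic vector fields on $Y^{\reg}$. Over compact subsets of $U$,
\[
|\nabla V|+|\Rm(V,\bar W,\cdot,\cdot)|\le C_\epsilon\,\rho^{-\epsilon}\quad\text{for every }\epsilon>0.
\]
In particular, these tensors are locally in $L^p(\omega^n)$ for all $p<\infty$.
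\end{cor}

Differentiating the Monge-Amp\`{e}re equation produces terms that are nonlinear in the complex Hessians of lower derivatives of $\phi$. The main step is therefore an estimate for the complex Hessian of a solution of $\Delta u=f$ which does not involve the curvature (Theorem \ref{hessian}). On a Calabi-Yau cone, a harmonic function of subquadratic growth is pluriharmonic \cite{HS,Chiu}, and Chiu-Sz\'{e}kelyhidi \cite{CS} used this fact in an iteration over scales, modulo pluriharmonic functions. We use the same kind of iteration, but we prove the decay directly on $X$ and uniformly at all points. At all but a bounded number of scales, $\omega$ has a potential $\psi$ that is close to the squared distance and for which $\log\psi$ is plurisubharmonic (Theorem \ref{potential}). On the sublevel sets of $\psi$, a twisted $L^2$-estimate gives a monotonicity formula with the sharp exponent (Lemma \ref{decay}).

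Our results fall short of the complete description of singularities that Li and Tian hoped for. We do not treat strata along which the analytic type of $X$ varies. We also do not know whether one can take $\epsilon=0$ in Theorem \ref{main}.

\section{Regularity along the strata}

Throughout, $X$ is a projective klt variety of dimension $n\ge2$, and $\theta$ is a positive multiple of the Fubini-Study form of an embedding. We assume that $c_1(X)=\lambda[\theta]$ with $\lambda\in\mathbb{R}$. Let $\Omega$ be an adapted volume form with Ricci form $\lambda\theta$. Locally it is a smooth nonvanishing multiple of $(v\wedge\bar v)^{1/m}$, where $v$ generates $\mathcal{O}(mK_X)$.

\begin{defn}\label{wkKE}
A weak K\"{a}hler-Einstein metric is a current $\omega=\theta+\sddbar\phi_0$, where $\phi_0$ is a bounded $\theta$-plurisubharmonic function with $\omega^n=e^{-\lambda\phi_0}\Omega$.
\end{defn}

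Such a current is a smooth metric on $X^{\reg}$ with $\Ric(\omega)=\lambda\omega$ \cite{EGZ,BBEGZ}. We put $\Delta=\tr_\omega\sddbar$. We normalize the Riemannian metric $g$ so that $\sddbar|z|^2$ gives the standard metric on $\mathbb{C}^n$. Then $\Delta=\frac14\Delta_g$, and $|\partial u|^2=\frac14|\nabla u|^2$ for real $u$. Integrals are taken over the regular locus, with the volume measure of $g$ unless they are integrals of forms.

Choose sections $s_j$ that generate the ideal of $X^{\sing}$ twisted by a very ample bundle, and put $\rho^2=\sum|s_j|^2$, scaled so that $\rho\le1/4$. The klt condition gives
\begin{equation}\label{integr}
\int_X\rho^{-a}\,\omega^n<\infty\quad\text{for some }a>0.
\end{equation}
We rely on the following theorem of Guo-Song-Sturm \cite[Theorem 1.1]{GSS}. The passage from the RCD property to the homeomorphism is due to Sz\'{e}kelyhidi \cite{Sz}.

\begin{thm}[\cite{GSS,Sz}]\label{RCD}
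The completion of $(X^{\reg},g)$, with the volume measure extended by zero, is a non-collapsed $RCD(K,2n)$ space for some $K$. The inclusion of $X^{\reg}$ into $X$ extends to a homeomorphism from the completion onto $X$.
\end{thm}

We identify the two spaces, and write $d_x$ for the distance from $x$ and $B(x,r)$ for metric balls. We use the following standard consequences of Theorem \ref{RCD} for small $r$.
\begin{itemize}
\item The Bishop-Gromov and Laplacian comparison theorems hold \cite{Gigli}, and $\vol B(x,r)$ is uniformly comparable to $r^{2n}$.
\item The scale invariant Sobolev and Poincar\'{e} inequalities hold, so Moser iteration applies.
\item If $\Delta u=f$ weakly on $B(x,r)$, then by \cite{Jiang}
\begin{equation}\label{grad}
\sup_{B(x,r/2)}|\nabla u|\le C\Big(r^{-1}\sup_{B(x,r)}|u|+r\sup_{B(x,r)}|f|\Big).
\end{equation}
\end{itemize}

We first show that $X^{\sing}$ is removable for functions of logarithmic growth.

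\begin{lem}\label{cutoff}
There are smooth functions $0\le\chi_j\le1$ with compact support in $X^{\reg}$, equal to $1$ on an exhausting sequence of sets, such that
\[
\int_X|\log\rho|^2|\nabla\chi_j|^2\to0 .
\]
\end{lem}
\begin{proof}
It suffices to prove that $\int_X|\nabla\log\rho|^2<\infty$. We can then take $\chi_j=\chi(-j^{-1}\log\rho)$, where $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

Let $u=\log(\rho^2+\delta)<0$ for small $\delta$. There is a constant $A$, independent of $\delta$, such that $T=A\theta+\sddbar u\ge0$. Normalize $\phi_0\le 0$, and let $\Theta=\omega^k\wedge\theta^{n-2-k}$. Then
\[
\int(-u)\,T\wedge(\omega-\theta)\wedge\Theta=\int(-\phi_0)\,T\wedge\sddbar u\wedge\Theta\le\|\phi_0\|_\infty\int T^2\wedge\Theta\le C .
\]
Replacing the factors $\omega$ by $\theta$ one at a time, we obtain
\begin{align*}
\int\sqrt{-1}\,\partial u\wedge\bar\partial u\wedge\omega^{n-1}
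&\le\int(-u)\,T\wedge\omega^{n-1}\le\int(-u)\,T\wedge\theta^{n-1}+C\\
&\le\int\sqrt{-1}\,\partial u\wedge\bar\partial u\wedge\theta^{n-1}+C' .
\end{align*}
On a log resolution of the ideal of $X^{\sing}$, we have locally $\log\rho^2=\sum a_i\log|t_i|^2$ plus a smooth function. The pull-back of $\theta^{n-1}$ restricts to zero on $\{t_i=0\}$, because the image of this divisor has dimension at most $n-2$. So $dt_i\wedge d\bar t_i\wedge\theta^{n-1}=O(|t_i|)$, and the last integral is bounded independently of $\delta$. Now let $\delta\to0$.
\end{proof}

\begin{lem}\label{remove}
Let $B=B(x,r)$, $q>n$ and $f\in L^q(B)$. Let $w\ge0$ be locally Lipschitz on $B\cap X^{\reg}$. Assume that $w=O(|\log\rho|)$ and that $\Delta w\ge-Ar^{-2}w-f$ on $B\cap X^{\reg}$. Then $w\in W^{1,2}_{loc}(B)$, the inequality holds weakly on $B$, and
\[
\sup_{B(x,r/2)}w\le C(A,q)\Big(r^{-2n}\int_Bw+r^{2-2n/q}\|f\|_{L^q(B)}\Big).
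\]
\end{lem}
\begin{proof}
Let $\zeta$ be a Lipschitz function with compact support in $B$. Testing the inequality with $\zeta^2\chi_j^2w$ and using Lemma \ref{cutoff}, we see that $\zeta\chi_jw$ is bounded in $W^{1,2}$. So $\zeta w\in W^{1,2}$. Testing with $\zeta\chi_j$ for $\zeta\ge0$ gives the weak inequality, since $\int\zeta|\nabla w||\nabla\chi_j|\to0$. The estimate follows by Moser iteration.
\end{proof}

The same cut-offs justify integration by parts across $X^{\sing}$ for bounded functions with square integrable Laplacian, and we will use them without further comment. In particular, \eqref{grad} applies to $\phi$, which satisfies $\Delta\phi=n$, and to the coordinates of a local embedding of $X$. Hence $\phi$ is locally Lipschitz and $\theta\le C\omega$. Since $\Omega\le\rho^{-N}\theta^n$ for some $N$, the Monge-Amp\`{e}re equation gives
\begin{equation}\label{poly}
C^{-1}\theta\le\omega\le C\rho^{-N}\theta .
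\end{equation}
By the {\L}ojasiewicz inequality, each $x\in X^{\reg}$ has a coordinate ball whose radius is a fixed power of $\rho(x)$ and on which $\theta$ is uniformly Euclidean. The local Calabi estimate depends polynomially on the radius and on the constants in \eqref{poly}; see \cite[Theorem 1.1]{SW}, applied to the flow $(1-\lambda t)\omega$. We shrink the ball, make a linear change of coordinates and apply Schauder estimates. After increasing $N$, this gives holomorphic coordinates on a ball containing $B(x,\rho(x)^N)$ in which
\begin{equation}\label{chart}
\tfrac12\delta_{ij}\le g_{i\bar j}\le2\delta_{ij},\qquad|\partial^l\phi|\le C_l\,\rho(x)^{-N_l}\quad(l\ge0).
\end{equation}
Here $\partial^l$ denotes real derivatives of order $l$.

Theorem \ref{main} is local, so we assume that $U$ is Stein. We fix $U'\Subset U$ and a radius $r_0=2^{-k_0}$ with $|\lambda|r_0^2\le1$ and $B(x,r_0)\Subset U$ for all $x\in U'$. Constants will never depend on the point $x\in U'$ or on the scale. We write $Y^\circ=\pi^{-1}(U^{\reg})$ and $\tilde B(x,r)=\pi^{-1}(B(x,r))\cap Y^\circ$, and we use the same letters for $\omega,\phi,\rho$ and their pull-backs. For a function $w$ on $Y^\circ$, $\pi_*w$ is its sum over the fibres.

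\begin{lem}\label{tensor}
\begin{enumerate}
\item[(a)] Holomorphic vector fields on $Y^\circ$ are bounded with respect to $\omega$ over compact subsets of $U$.
\item[(b)] Let $p\in L^2(\tilde B(x,r))$ be real and pluriharmonic. Then $p$ is bounded over compact subsets of $B(x,r)$, and
\[
\sup_{\tilde B(x,r/2)}|\nabla p|^2\le Cr^{-2n-2}\int_{\tilde B(x,r)}p^2 .
\]
\end{enumerate}
\end{lem}
\begin{proof}
Let $T$ be the vector field in (a), or the holomorphic form $\partial p$ in (b). Then $|T|$ is locally bounded by a power of $\rho^{-1}$. In case (b) this follows from interior estimates in the charts \eqref{chart}. In case (a), $T$ applied to the coordinates of $U$ gives holomorphic functions on $Y^\circ$. They extend to $Y$ by normality, so $|T|_\theta$ is locally bounded and \eqref{poly} applies.

The Bochner formula $\Delta|T|^2=|\nabla T|^2\pm\lambda|T|^2$ gives $\Delta\log(1+|T|^2)\ge-|\lambda|$. Lemma \ref{remove}, applied to $\pi_*\log(1+|T|^2)$, shows that $T$ is locally bounded. In case (b), the function $(\pi_*p^2)^{1/2}$ then has locally bounded gradient, so it is locally bounded. The estimate follows from Lemma \ref{remove} for $\pi_*|T|^2$ and the Caccioppoli inequality.
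\end{proof}

For vector fields on singular shrinkers, part (a) appears in \cite{HZ}. The next two sections prove the following estimate.

\begin{thm}\label{hessian}
Let $u$ be a smooth function on $Y^\circ$, and let $f=\Delta u$. Assume that, over each compact subset of $U$,
\[
|u|\le C,\qquad|f|\le C_\epsilon\rho^{-\epsilon}\ \text{ for all }\epsilon>0,\qquad|\nabla f|\le\rho^{-N'}\ \text{ for some }N'.
\]
Then $u$ extends continuously to $Y$. Over each compact subset of $U$, we have $|\nabla u|\le C$ and $|\sddbar u|\le C_\epsilon\rho^{-\epsilon}$ for all $\epsilon>0$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
For a word $I=V_1\cdots V_k$, put $u_I=V_1\cdots V_k\phi$ and $A_I=\omega^{-1}\sddbar u_I$. The Lie derivative along a holomorphic or antiholomorphic vector field commutes with $\sddbar$. Therefore
\[
\sddbar u_I=L_{V_1}\cdots L_{V_k}\omega .
\]
In local coordinates, $\log\det(g_{i\bar j})+\lambda\phi$ is pluriharmonic. If $V$ is holomorphic, it follows that
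\[
c_V:=\Delta(V\phi)+\lambda V\phi=\partial_iV^i+V\big(\log\det(g_{i\bar j})+\lambda\phi\big)
\]
is a holomorphic function on $Y^\circ$, and hence on $Y$. The conjugate statement holds for antiholomorphic fields. We differentiate this identity repeatedly, using $L_V(\omega^{-1})=-\omega^{-1}(L_V\omega)\omega^{-1}$. The result is
\begin{equation}\label{diffeq}
\Delta u_I=-\lambda u_I+c_I+\sum\pm\tr(A_{I_1}\cdots A_{I_j}).
\end{equation}
Here $c_I$ is holomorphic or antiholomorphic on $Y$. The sum is finite, and in each term $j\ge2$ and the words $I_1,\dots,I_j$ are shorter than $I$.

We argue by induction on $k$. The theorem holds for $k=0$, since $\phi$ is locally Lipschitz. Assume that it holds for shorter words. Then $u_I=V_1(u_{V_2\cdots V_k})$ is bounded over compact sets by Lemma \ref{tensor}(a). The right side of \eqref{diffeq} is $O(\rho^{-\epsilon})$ for every $\epsilon>0$. Its gradient is bounded by a power of $\rho^{-1}$, by \eqref{chart} and the Cauchy estimates for $c_I$ and the $V_i$. Theorem \ref{hessian} completes the induction.
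\end{proof}

\begin{proof}[Proof of Corollaries \ref{strata} and \ref{curv}]
Let $z_1,\dots,z_k$ be the coordinates on $D^k$. By Theorem \ref{main}, all derivatives of $\phi$ in $z$ and $\bar z$ extend continuously from $Y^\circ$ to $Y$. Thus $\phi$ is smooth on every slice $D^k\times\{y'\}$ that meets $Y^\circ$, since such a slice leaves $Y^\circ$ only in a proper analytic subset. These slices are dense, and the claim for all slices follows by taking limits. Lemma \ref{tensor}(b) gives $\sum\sqrt{-1}\,dz_i\wedge d\bar z_i\le C\omega$ locally, so $(\phi_{z_i\bar z_j})$ is positive definite on every slice.

For Corollary \ref{curv}, note that $\sddbar(V\phi)$ has components $\nabla_iV_{\bar j}$, and that $V\bar W\phi=\langle V,W\rangle$. Now use the identity
\[
\partial_i\partial_{\bar j}\langle V,W\rangle=\langle\nabla_iV,\nabla_jW\rangle-\Rm(V,\bar W,\partial_i,\partial_{\bar j}).
\]
The $L^p$ bounds follow from \eqref{integr}.
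\end{proof}

\section{Conical K\"{a}hler potentials}

This section takes place on $X$, and the cover plays no role. We call $(x,r)$ {\it $\eta$-conical} if
\[
r\le\eta r_0\quad\text{and}\quad\vol B(x,2r)\ge(1-\eta)2^{2n}\vol B(x,r).
\]
By the Bishop-Gromov inequality and non-collapsing, the number of $k\ge k_0$ for which $(x,2^{-k})$ is not $\eta$-conical is bounded independently of $x$. We write $\Psi$ for a quantity that tends to zero with $\eta$ when the other parameters are fixed. When we rescale $\omega$, we rescale $\phi$ by the same factor and write $B_s=B(x,s)$.

The first lemma is essentially due to Cheeger-Colding \cite{CC}.

\begin{lem}\label{CCb}
Suppose that $(x,2r)$ is $\eta$-conical, with $\eta$ small. There is a function $b$ on $B(x,2r)$ with $\Delta b=n$ such that the following hold on $B=B(x,r)$, where $A=\nabla^2b-2g$.
\begin{enumerate}
\item[(i)] $|\nabla b|\le Cr$ and $|b-d_x^2|\le\Psi r^2$.
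\item[(ii)] $\int_B\big(r^{-2}|\nabla(b-d_x^2)|^2+|A|^2\big)\le\Psi r^{2n}$.
\item[(iii)] $\int|A|u^2\le\Psi\int(r^2|\nabla u|^2+u^2)$ for all Lipschitz $u$ with compact support in $B\cap X^{\reg}$.
\end{enumerate}
\end{lem}
\begin{proof}
Rescale so that $r=1$. By Laplacian comparison, $\Delta d_x^2\le n+\Psi$ as measures on $B_4$. Let $\chi=\chi(d_x)$ be a cut-off that equals $1$ on $B_2$ and is supported in $B_4$. Then
\[
\int\chi\,(n-\Delta d_x^2)=\int\big(n\chi+\tfrac12d_x\chi'\big).
\]
The right side would vanish if $\vol B_s$ were proportional to $s^{2n}$ for $2\le s\le4$, so its size is at most $\Psi$. Hence $n-\Delta d_x^2$ has total variation at most $\Psi$ on $B_2$.

Solve $\Delta b=n$ with $b-d_x^2\in W^{1,2}_0(B_2)$. Then $|b|\le C$, and testing with $b-d_x^2$ gives $\int|\nabla(b-d_x^2)|^2\le\Psi$. Together with \eqref{grad} and the Poincar\'{e} inequality, this proves (i) on $B_{3/2}$.

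The function $w=|\partial b|^2-b$ satisfies $\int_{B_{3/2}}|w|\le\Psi$. On $X^{\reg}$ we have
\begin{equation}\label{bochw}
8\Delta w=|A|^2+\Ric(\nabla b,\nabla b),\qquad\nabla w=\tfrac12A(\nabla b).
\end{equation}
For $u$ supported in $B_{3/2}\cap X^{\reg}$, multiply the first identity by $u^2$ and integrate by parts. Using the second identity, we get
\begin{equation}\label{kato}
\int|A|^2u^2\le C\int(|\nabla u|^2+u^2).
\end{equation}
In particular, $A$ and $\nabla w$ are locally square integrable in $B_{3/2}$. Now test \eqref{bochw} with a cut-off that is a function of $b$, equals $1$ on $B_1$ and is supported in $B_{3/2}$. Its Laplacian is bounded, so $\int_{B_1}|A|^2\le\Psi$. This proves (ii).

Finally, for $\delta>0$,
\[
\int|A|u^2\le\delta\int u^2+\Big(\int|A|^2u^2\Big)^{1/2}\Big(\int_{\{|A|>\delta\}}u^2\Big)^{1/2}.
\]
The set $\{|A|>\delta\}\cap B_1$ has volume at most $\delta^{-2}\Psi$. So (iii) follows from \eqref{kato} and the Sobolev inequality.
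\end{proof}

We want to replace $b$ by a genuine K\"{a}hler potential. The obstruction is measured by
\[
\mathcal{N}(x,r)=\inf_f\Big(r^{-2n-2}\int_{B(x,r)}|d^c(\phi-d_x^2)-df|^2\Big)^{1/2}.
\]
Here $d^c=\sqrt{-1}(\bar\partial-\partial)$, and $f$ ranges over the real functions in $W^{1,2}_{loc}(B(x,r))$. This quantity is scale invariant.

\begin{lem}\label{gauge}
For every $\delta>0$, the number of $k\ge k_0$ with $\mathcal{N}(x,2^{-k})>\delta$ is bounded independently of $x\in U'$.
\end{lem}
\begin{proof}
We claim that there is a fixed $L=2^\ell$ such that
\begin{equation}\label{contract}
\mathcal{N}(x,r)\le\tfrac12\mathcal{N}(x,Lr)+\Psi
\end{equation}
whenever $(x,2Lr)$ is $\eta$-conical. Rescale so that $r=1$, and let $b$ be given by Lemma \ref{CCb} at radius $L$. The forms $df$ that lie in $L^2(B_L)$ form a closed subspace, by the Poincar\'{e} inequality. So we can choose $f$ such that
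\[
\gamma=d^c(\phi-b)-df
\]
has the least norm in $L^2(B_L,e^{-b})$. By Lemma \ref{CCb},
\begin{equation}\label{outer}
\int_{B_L}|\gamma|^2e^{-b}\le CL^{2n+2}\mathcal{N}(x,L)^2+\Psi,\qquad|d\gamma|\le C|A| .
\end{equation}
Minimality gives $\operatorname{div}(e^{-b}\gamma)=0$. Since $d^c(\phi-b)$ is divergence free, this says that
\[
\Delta_gf-\langle\nabla b,\nabla f\rangle=-\langle db,d^c(\phi-b)\rangle .
\]
The right side is bounded. So $f$ is locally bounded by Moser iteration, and $e^{-b/2}f$ has locally bounded Laplacian. By \eqref{grad}, $\gamma$ is locally bounded in $B_L$. It is smooth on $X^{\reg}$.

Let $\chi$ be a Lipschitz function with compact support in $B_L\cap X^{\reg}$. The weighted Bochner formula for the $1$-form $\chi\gamma$ reads
\[
\int\big(|\nabla(\chi\gamma)|^2+(\Ric+2g+A)(\chi\gamma,\chi\gamma)\big)e^{-b}
=\int\big(|d(\chi\gamma)|^2+\gamma(\nabla\chi)^2\big)e^{-b}.
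\]
For small $\eta$, we absorb the term containing $A$ by Lemma \ref{CCb}(iii) with $u=|\chi\gamma|$. If $|\chi|\le1$, we obtain
\[
\frac32\int\chi^2|\gamma|^2e^{-b}\le\Psi+3\int|\nabla\chi|^2|\gamma|^2e^{-b}.
\]
Since $\gamma$ is locally bounded, Lemma \ref{cutoff} allows the support of $\chi$ to meet $X^{\sing}$. Take $\chi=(e^{-d_x/4}-e^{-L/8})_+$. Then $3|\nabla\chi|^2\le\frac38(\chi^2+e^{-L/4})$. With \eqref{outer} and Lemma \ref{CCb}(ii), this gives
\[
\mathcal{N}(x,1)^2\le CL^{2n+2}e^{-L/4}\mathcal{N}(x,L)^2+\Psi ,
\]
where $C$ does not depend on $L$. So \eqref{contract} holds once $L$ is large.

Choose $\eta$ so that $\Psi\le\delta/4$ in \eqref{contract}, and put $m_k=(\mathcal{N}(x,2^{-k})-\delta/2)_+$. Then $m_k\le\frac12m_{k-\ell}$ for all but a bounded number of $k$. For every $k\ge k_0+\ell$ we have the trivial bound $m_k\le L^{n+1}(m_{k-\ell}+\delta)$. The first $\ell$ terms are bounded because $\phi$ is Lipschitz. Hence $\sum m_k$ is bounded independently of $x$, and the lemma follows.
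\end{proof}

We now use a peak section, as in \cite{DS1,LS}.

\begin{thm}\label{potential}
For every $\epsilon>0$ there is $K_\epsilon$ with the following property. For each $x\in U'$ and all but at most $K_\epsilon$ of the radii $r=2^{-k}\le r_0$, there is a Lipschitz function $\psi$ on $B(x,r)$, smooth on $X^{\reg}$, such that
\begin{equation}\label{goodpsi}
\sddbar\psi=\omega,\qquad|\psi-d_x^2|\le\epsilon r^2,\qquad|\partial\psi|^2\le\psi .
\end{equation}
\end{thm}
\begin{proof}
Let $\Lambda$ be a large power of $2$. In this proof, $o(1)$ denotes a quantity that becomes arbitrarily small if we first choose $\Lambda$ large and then $\eta$ small. By Lemma \ref{gauge}, we may assume that $(x,2\Lambda r)$ is $\eta$-conical and that $\mathcal{N}(x,\Lambda r)\le\eta$. Rescale so that $r=1$, and let $b$ be given by Lemma \ref{CCb} at radius $\Lambda$.

There is a real function $f$ with $\int_{B_\Lambda}|d^c(\phi-b)-df|^2\le\Psi$. The $(0,1)$-part of this form is $\sqrt{-1}\,\bar\partial G$, where $G=\phi-b+\sqrt{-1}f$. Let $\chi$ be a cut-off that equals $1$ on $B_{\Lambda-2}$ and is supported in $B_{\Lambda-1}$. Then $\sigma=\chi e^{G/2}$ satisfies
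\[
|\sigma|^2e^{-\phi}=\chi^2e^{-b},\qquad\int|\bar\partial\sigma|^2e^{-\phi}=o(1).
\]
The manifold $U^{\reg}$ carries a complete K\"{a}hler metric, and $\Ric(\omega)+\sddbar\phi\ge\omega/2$ after rescaling. By H\"{o}rmander's estimate \cite{Dem}, there is a holomorphic function $s$ on $U^{\reg}$ with $\int|s-\sigma|^2e^{-\phi}=o(1)$. It extends to $U$ by normality and is locally Lipschitz.

Put $P=|s|^2e^{-\phi}$ and $Q=|\partial s-s\,\partial\phi|^2e^{-\phi}$. Both are locally bounded. The Bochner formulas for holomorphic sections (see \cite[Section 2]{DS1}) give
\[
\Delta P=Q-nP,\qquad\Delta Q\ge-CQ .
\]
Since $\int_{B_8}P\le C$, the first formula gives $\int_{B_6}Q\le C$. Lemma \ref{remove} then gives $Q\le C$ on $B_3$. So $\sqrt P$ is uniformly Lipschitz on $B_3$, and so is $b$, by \eqref{grad}. As $\sqrt P-e^{-b/2}$ is $o(1)$ in $L^2(B_8)$, it is uniformly $o(1)$ on $B_2$.

In particular, $s$ has no zero on $B_2$. The function $\psi_0=-\log P$ is a potential of $\omega$ there, and $|\psi_0-b|=o(1)$. Since $\psi_0-b$ is harmonic, its gradient is $o(1)$ on $B_{3/2}$. Hence $w=|\partial\psi_0|^2-\psi_0$ is bounded and is $o(1)$ in $L^1(B_{3/2})$. Formula \eqref{bochw}, with $\psi_0$ in place of $b$, gives $\Delta w\ge-o(1)$. By Lemma \ref{remove}, $w\le o(1)$ on $B_1$. We take $\psi=\psi_0+\sup_{B_1}w_+$.
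\end{proof}

\section{The estimate for the complex Hessian}

We need the twisted $L^2$-estimate of Ohsawa-Takegoshi and Demailly with its sharp constant, in the form given in \cite[Lemma 4.2]{GZ}.

\begin{lem}[\cite{GZ}]\label{twisted}
Let $(M^n,\omega)$ be a K\"{a}hler manifold that admits some complete K\"{a}hler metric. Let $F$ be a Hermitian holomorphic line bundle on $M$ with curvature form $\Theta$. Let $a,c$ be smooth functions, bounded between positive constants, such that
\[
a\Theta-\sddbar a-c^{-1}\sqrt{-1}\,\partial a\wedge\bar\partial a\ge\kappa\,\omega
\]
for a constant $\kappa>0$. Then every $\bar\partial$-closed $F$-valued $(n,1)$-form $\beta\in L^2$ can be written as $\beta=\bar\partial h$, with $\int(a+c)^{-1}|h|^2\le\kappa^{-1}\int|\beta|^2$.
\end{lem}

For a real function $u$ on $\tilde B(x,r)$, put
\[
E(u,r)=\inf_p\Big(r^{-2n}\int_{\tilde B(x,r)}(u-p)^2\Big)^{1/2},
\]
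where $p$ ranges over the real pluriharmonic functions on $\tilde B(x,r)$.

\begin{lem}\label{decay}
There is a constant $C_0=C_0(n)$ with the following property. Let $0<\tau<1/4$ and $r\le r_0$, and suppose that $B(x,r)$ carries a function $\psi$ satisfying \eqref{goodpsi} with $\epsilon=\tau^2$. Let $u\in L^2(\tilde B(x,r))$ be harmonic and bounded over compact subsets of $B(x,r)$. Then
\[
E(u,\tau r)\le C_0\tau^2E(u,r).
\]
\end{lem}
\begin{proof}
Rescale so that $r=1$; then $|\lambda|\le1$. For $4\tau^2\le t\le1/2$, the set $\{\psi<t\}$ is relatively compact in $B_1$. It is Stein, since it has a continuous strictly plurisubharmonic exhaustion \cite{Nar}. Its regular part therefore has a complete K\"{a}hler metric \cite{Dem}, and so does the preimage $W_t$ of this regular part in $Y^\circ$. Define
\[
H(t)=\min_p\int_{W_t}(u-p)^2(t-\psi),
\]
where $p$ ranges over the real pluriharmonic functions on $W_t$. The function $H$ is nondecreasing. We will show that
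\begin{equation}\label{mono}
tH'(t)\ge(n+3-t)H(t)
\end{equation}
at every point $t$ where $H$ is differentiable.

Fix such a $t$. Put $a=t-\psi$ and $v=u-p$, where $p$ is the minimizer. By Lemma \ref{tensor}(b), $v$ is bounded over compact subsets of $\{\psi<t\}$. Using the same $p$ as a competitor for $t'<t$, and letting $t'\to t$, we obtain
\begin{equation}\label{envelope}
H'(t)\ge\int_{W_t}v^2 .
\end{equation}
In particular, this integral is finite. Next, $\Delta v^2=2|\partial v|^2$ and $\Delta a^2=2|\partial\psi|^2-2na$. We test the first equation with $(a-\delta)_+^2$ and let $\delta\to0$. This gives
\begin{equation}\label{parts}
\int_{W_t}v^2|\partial\psi|^2=nH(t)+\int_{W_t}|\partial v|^2a^2 .
\end{equation}

To bound the last term from below, regard $\bar\partial v$ as an $(n,1)$-form with values in the anticanonical bundle. Give this bundle the metric induced by $\omega$, multiplied by $a^2$. Its curvature is
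\[
\Theta=\lambda\omega+2a^{-1}\omega+2a^{-2}\sqrt{-1}\,\partial a\wedge\bar\partial a .
\]
With $c=a/2$, the left side in the hypothesis of Lemma \ref{twisted} equals $(3+\lambda a)\omega$. Since $\psi\ge0$, this is at least $(3-t)\omega$. We apply the lemma on $W_{t-\delta}$ and take a weak limit as $\delta\to0$. We obtain a function $h$ on $W_t$ with $\bar\partial h=\bar\partial v$ and
\[
\frac23\int_{W_t}|h|^2a\le\frac1{3-t}\int_{W_t}|\bar\partial v|^2a^2 .
\]
By minimality, $v$ is orthogonal in $L^2(W_t,a)$ to the real and imaginary parts of the holomorphic function $v-h$. So $\int v^2a\le\int|h|^2a$. Since $v$ is real, we conclude that
\begin{equation}\label{gap}
\int_{W_t}|\partial v|^2a^2\ge(2-t)H(t).
\end{equation}

Now $t=a+\psi\ge a+|\partial\psi|^2$. Combining \eqref{envelope}, \eqref{parts} and \eqref{gap}, we get
\[
tH'(t)\ge H(t)+\int_{W_t}v^2|\partial\psi|^2\ge(n+3-t)H(t),
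\]
which is \eqref{mono}. Since $H$ is monotone, we may integrate this inequality and obtain
\[
H(4\tau^2)\le e^{1/2}(8\tau^2)^{n+3}H(1/2).
\]
Finally, $H(1/2)\le E(u,1)^2$. On $B_\tau$ we have $4\tau^2-\psi\ge2\tau^2$, so $H(4\tau^2)\ge2\tau^{2n+2}E(u,\tau)^2$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hessian}]
We may assume that $u$ is real. By \eqref{integr}, $f$ lies in $L^q$ over compact subsets of $U$ for every $q<\infty$. Fix $0<\epsilon<1/2$ and $x\in U'$.

For $r\le r_0$, solve $\Delta u_r=f$ with $u_r$ in the $W^{1,2}$-closure of $C_c^\infty(\tilde B(x,r))$. The Sobolev and Poincar\'{e} inequalities on $X$, applied to $(\pi_*u_r^2)^{1/2}$, give
\[
\Big(r^{-2n}\int_{\tilde B(x,r)}u_r^2\Big)^{1/2}\le Cr^{2-\epsilon}.
\]
The function $(\pi_*u_r^2)^{1/2}$ lies in $W^{1,2}_0(B(x,r))$, and its Laplacian is at least $-(\pi_*f^2)^{1/2}$ weakly. So $u_r$ is locally bounded by Moser iteration. Thus $u-u_r$ is harmonic and locally bounded.

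Choose a power $\tau<1/4$ of $1/2$ with $C_0\tau^\epsilon\le1/2$. Put $r_k=\tau^kr_0$ and $e_k=r_k^{\epsilon-2}E(u,r_k)$. By Theorem \ref{potential}, Lemma \ref{decay} applies to $u-u_{r_k}$ for all but at most $K_{\tau^2}$ values of $k$. For these $k$ it gives
\[
e_{k+1}\le\tfrac12e_k+C .
\]
For the remaining $k$ we use the trivial bound $e_{k+1}\le\tau^{-n-2}e_k$. Since $e_0\le C$, the sequence $e_k$ is bounded independently of $k$ and $x$. Hence there are pluriharmonic functions $p_k$ on $\tilde B(x,r_k)$ with
\begin{equation}\label{camp}
\Big(r_k^{-2n}\int_{\tilde B(x,r_k)}(u-p_k)^2\Big)^{1/2}\le Cr_k^{2-\epsilon}.
\end{equation}
By Lemma \ref{tensor}(b), $|\nabla p_0|\le C$ and $|\nabla(p_{k+1}-p_k)|\le Cr_k^{1-\epsilon}$ over $\tilde B(x,r_{k+1}/2)$. Summing over $k$, we find that $|\nabla p_k|\le C$ over $\tilde B(x,r_k/2)$, uniformly in $k$.

Now let $x\in X^{\reg}$. Choose $M>\max(N,N_3,N')$, where $N$ and $N_3$ are the exponents for the charts \eqref{chart}. This number does not depend on $\epsilon$. Let $k$ be the first index with $r_k\le\rho(x)^M$. The ball $B(x,r_k)$ lies in one of these charts, and the cover is trivial over it. After rescaling by $r_k^{-1}$, the coefficients of $\Delta$ are uniformly elliptic and uniformly Lipschitz. On this ball, $|f|\le C\rho(x)^{-\epsilon}$ and $r_k|\nabla f|\le C$. Apply the Schauder estimate to $\Delta(u-p_k)=f$ and use \eqref{camp}. At the points over $x$ we get
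\[
r_k^{-1}|\nabla(u-p_k)|+|\sddbar(u-p_k)|\le C\big(r_k^{-\epsilon}+\rho(x)^{-\epsilon}\big)\le Cr_k^{-\epsilon}.
\]
Since $\sddbar p_k=0$, it follows that $|\nabla u|\le C$ and $|\sddbar u|\le C\rho^{-M\epsilon}$. As $\epsilon$ is arbitrary, both estimates are proved.

It remains to prove continuity. The elementary symmetric functions of the values of $u$ on the fibres of $\pi$ have locally bounded gradient on $U^{\reg}$. By Theorem \ref{RCD}, they extend continuously to $U$. So the set of limit values of $u$ at a point $y\in Y$ is finite. It is also connected, because $Y$ is normal and $y$ therefore has arbitrarily small neighborhoods whose intersection with $Y^\circ$ is connected. Hence $u$ has a limit at $y$.
\end{proof}

\end{document}
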